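\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\T}{^{\intercal}}
\DeclareMathOperator{\IP}{IP}
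\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{Near-quadratic upper bounds on the diameter of\\ $\Delta$-modular polyhedra and their integer hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An integer matrix of rank $m$ is $\Delta$-modular if its $m\times m$ minors are at most $\Delta$ in absolute value.
We prove that a polyhedron in $\R^m$ with a $\Delta$-modular constraint matrix has diameter $O(\Delta m^2\log^2(m\Delta))$ for every right-hand side.
The previous bound of this kind, due to Dadush and H\"ahnle, is $O(\Delta^2m^3\log(m\Delta))$, so the result is new already for totally unimodular matrices.
Up to a factor $\log^2(2\Delta)$, we prove the same bound for the integer hull, which may have super-polynomially many facets.
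As far as we know, no polynomial bound on its diameter was available.
In both cases the linear dependence on $\Delta$ is necessary.
For an integer program with $m$ equations, $n$ variables, and box constraints, the linear relaxation and the integer hull both have diameter at most $\Delta m(n-m)$ times logarithmic factors.
The analysis also bounds the length of the path taken by a randomized shadow vertex rule.
\end{abstract}

\section{Introduction.}

Consider an integer program whose variables are subject to equations and to lower and upper bounds.
Its feasible set and that of its linear relaxation are
\[
\IP:=\{\bx\in\Z^n\colon A\bx=\bb,\ \bl\le\bx\le\bu\}
\quad\text{and}\quad
\LP:=\{\bx\in\R^n\colon A\bx=\bb,\ \bl\le\bx\le\bu\},
\]
where $A\in\Z^{m\times n}$ has rank $m$, $\bb\in\Z^m$, and $\bl,\bu\in(\Z\cup\{\pm\infty\})^n$.
Let $\Delta(A)$ be the largest absolute value of an $m\times m$ minor of $A$.
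For $\Delta\in\Z_{\ge1}$, the matrix is {\bf $\Delta$-modular} when $\Delta(A)\le\Delta$.
For each $\bc\in\R^n$, the same matrix defines a polyhedron in inequality form and its {\bf integer hull},
\[
P:=\{\by\in\R^m\colon A\T\by\le\bc\}
\quad\text{and}\quad
P_I:=\conv(P\cap\Z^m).
\]

A small value of $\Delta$ limits the complexity of these sets in several ways.
Lee, Paat, Stallknecht, and Xu~\cite[Theorem 2]{LPSX} bounded the number of columns of $A$ by a polynomial in $m$ and $\Delta$.
Their theorem implies that
\begin{equation}\label{eqColumns}
\text{a $\Delta$-modular matrix with $m$ rows has at most $(m^2+m)\Delta^2$ distinct nonzero columns.}
\end{equation}
They deduced that the distance from a vertex of $\LP$ to a nonempty $\IP$ is also polynomial in $m$ and $\Delta$.
The column bound has since been sharpened~\cite{AS,PSWX,PGTM}.
Behind this work lies the question of how efficiently one can optimize over $\Delta$-modular systems.
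For integer programs, a polynomial time algorithm is known when $\Delta\le2$~\cite{AWZ}.
The case of larger fixed $\Delta$ is open~\cite{FGH}, and we do not settle it.
Our subject is the geometric side of the question: how many edges must an algorithm traverse if it moves from vertex to vertex?

The {\bf diameter} $\diam Q$ of a pointed polyhedron $Q$ is the diameter of the graph formed by its vertices and bounded edges.
It is a lower bound on the worst-case number of steps of every simplex method.
For arbitrary polyhedra, Kalai and Kleitman~\cite{KK} proved a quasi-polynomial bound.
Dyer and Frieze~\cite{DF} proved a polynomial bound for totally unimodular (TU) matrices.
When the minors of $A$ of \emph{all} sizes are at most $\Delta$ in absolute value, Bonifas et al.~\cite{BDEHN} showed $\diam P\in O(\Delta^2m^4\log(m\Delta))$, with $m^{3.5}$ in place of $m^4$ if $P$ is bounded.
Algorithmic results followed in~\cite{BR,EV}.
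Under the same assumption, Dadush and H\"ahnle~\cite{DH} obtained
\begin{equation}\label{eqDH}
\diam P\in O\left(\Delta^2m^3\log(m\Delta)\right).
\end{equation}
To our knowledge, this is the best bound in terms of $m$ and $\Delta$, even for TU matrices.
Ekbatani et al.~\cite{ENV} used the work of Dadush and H\"ahnle to prove a bound for polyhedra in standard form; it gives $\diam\LP\in O(\Delta m(n-m)^3\log(n\Delta))$ when $\bl=\mathbf 0$ and $\bu\equiv\infty$.
Narayanan et al.~\cite{NSS} found a bound for polytopes that is nearly quadratic in the dimension, but it depends on the right-hand side as well as on the matrix.
Borgwardt, Grewe, and Lee~\cite{BGL} began to approach the TU case through Seymour's decomposition theorem.

Less is known about integer hulls.
Kleinschmidt and Onn~\cite{KO} showed that a polytope with vertices in $\{0,\dotsc,k\}^m$ has diameter at most $km$, but for $P_I$ the value of $k$ grows with $\bc$.
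The bounds of the previous paragraph do not apply either, because the facets of $P_I$ are not described by $A$.
Already for $\Delta=2$, an integer hull need not have a linear extended formulation of polynomial size~\cite[Theorem 5.4]{CWZ}.

\subsection{Statement of results.}

Throughout, $A$ is $\Delta$-modular, and every polyhedron whose diameter we discuss is assumed to have a vertex.
Inside $O(\cdot)$, the expression $\log x$ stands for $\ln(2x)$.

Our first main result improves~\eqref{eqDH} by a factor of $m\Delta$, up to one logarithm.
Only the $m\times m$ minors need to be bounded, and $P$ may be unbounded or degenerate.

\begin{theorem}[The diameter of $P$]\label{thmP}
For every $\bc\in\R^n$, we have
\[
\diam P\in O\left(\Delta m^2\log^2(m\Delta)\right).
\]
In particular, a polyhedron in $\R^m$ with a TU constraint matrix has diameter $O(m^2\log^2m)$.
\end{theorem}

Our second main result shows that imposing integrality costs very little.

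\begin{theorem}[The diameter of the integer hull]\label{thmPI}
For every $\bc\in\R^n$, we have
\[
\diam P_I\in O\left(\Delta m^2\log^2(m\Delta)\log^2\Delta\right).
\]
\end{theorem}

The dependence on $\Delta$ in both theorems is optimal up to logarithmic factors.

\begin{proposition}[A lower bound]\label{propLower}
For all $m\ge2$ and $\Delta\ge1$, there is a polytope $P\subseteq\R^m$ with a $\Delta$-modular constraint matrix such that $P=P_I$ and $\diam P\ge(m-1)\Delta+1$.
\end{proposition}

For programs with box constraints, we obtain bounds that are nearly linear in the number of variables.

\begin{theorem}[Programs with box constraints]\label{thmBox}
For all $\bb$, $\bl$, and $\bu$, we have
\begin{align*}
\diam\LP&\in O\left(\Delta m(n-m)\log^2(n\Delta)\right),\\
\diam\conv\IP&\in O\left(\Delta m(n-m)\log^2(n\Delta)\log^2\Delta\right).
\end{align*}
\end{theorem}

The paths behind Theorem~\ref{thmP} are those of a {\bf shadow vertex rule}, which moves the objective vector along line segments and keeps track of the optimal vertex.
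Such a rule does not need to know its destination in advance.

\begin{theorem}[A shadow vertex rule]\label{thmSimplex}
Let $\bb\in\Z^m$ be such that $\max\{\bb\T\by\colon\by\in P\}$ is finite, and set $\Delta_{\bb}:=\max\{\Delta,\Delta([A|\bb])\}$.
Starting from any vertex of $P$, a randomized shadow vertex rule reaches an optimal vertex along an expected number of
\[
O\left(\Delta m^2\log(m\Delta)\log(m\Delta_{\bb})\right)
\]
edges.
\end{theorem}

We follow Dadush and H\"ahnle~\cite{DH} in translating a segment of objective vectors at random and counting how often it passes from one normal cone to the next.
Their count rests on a lower bound for the Euclidean width of each normal cone.
We instead label each vertex by a nonnegative combination of columns of $A$, and we count crossings by integrating these labels by parts against a Gaussian density adapted to $A$.
The labels need only be monotone along edges.
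They need not lie in the normal cones, and this is what allows us to treat $P_I$ without knowing its facets.

Section~\ref{secLower} gives the example for Proposition~\ref{propLower}.
Section~\ref{secShadow} develops the counting argument.
We apply it in Sections~\ref{secP},~\ref{secPI},~\ref{secBox}, and~\ref{secSimplex} to prove Theorems~\ref{thmP},~\ref{thmPI},~\ref{thmBox}, and~\ref{thmSimplex}, in this order.

\medskip
\noindent{\bf Notation and preliminaries.}
Vectors are set in bold, and $\be^i$ is the $i$th standard unit vector.
A {\bf basis} is a set of $d$ linearly independent vectors in $\R^d$, which we also regard as a matrix.
We write $\dist(\bv,\bw)$ for the distance between two vertices in the graph of a polyhedron.

Let $Q\subseteq\R^d$ be a pointed polyhedron, not necessarily of full dimension.
The {\bf normal cone} $N(\bv)$ of a vertex $\bv$ consists of the objective vectors that are maximized over $Q$ at $\bv$.
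These cones are $d$-dimensional, their interiors are disjoint, and their union is the set of objective vectors that are bounded from above on $Q$.
The facets of $N(\bv)$ correspond to the edges at $\bv$: an edge that leaves $\bv$ in the direction $\by$ gives a facet with inner normal $-\by$.
For a bounded edge $[\bv,\bw]$ this facet is $W(\bv,\bw):=N(\bv)\cap N(\bw)$, and we call it a {\bf wall}.
Integrals over facets are taken with respect to $(d-1)$-dimensional volume.

A nonempty integer hull of a rational polyhedron is a polyhedron with the same recession cone~\cite[\S16.2]{S}.
We also use two standard facts about Gaussian variables.
A standard Gaussian $G$ satisfies $\Pr(|G|\ge\mu)\le2e^{-\mu^2/2}$.
If $G_1,\dotsc,G_N$ are centered Gaussians of variance at most $4$, not necessarily independent, then
\begin{equation}\label{eqMax}
\E\max_i|G_i|\le2\sqrt{2\ln(2N)}.
\end{equation}

\section{A proof of Proposition~\ref{propLower}.}\label{secLower}

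Let $A$ consist of the columns $\pm\be^1$ and $\pm(k\be^1-\be^i)$ for $k=0,\dotsc,\Delta$ and $i=2,\dotsc,m$.
Up to signs, these columns belong to the lower bound construction in~\cite[Section 2]{LPSX}.
A basis in $A$ contains, for each $i\ge2$, a column involving $\be^i$, and it contains one further column.
Its absolute determinant is therefore $1$ or $|k-k'|$ for some $k,k'\in\{0,\dotsc,\Delta\}$.
Hence $A$ is $\Delta$-modular.

Set $\tau:=(m-1)\Delta+1$.
Partition $\{1,\dotsc,\tau-1\}$ into sets $D_2,\dotsc,D_m$ of cardinality $\Delta$, and define
\[
f_i(t):=\sum_{j\in D_i}\max\{t-j,0\}
\quad\text{and}\quad
g_i(t):=\Delta t-f_i(t)+\Delta\tau+1.
\]
The function $f_i$ is convex and $g_i$ is concave.
Both have slopes in $\{0,\dotsc,\Delta\}$ and a breakpoint at every element of $D_i$.
Moreover, $f_i<g_i$ on $[0,\tau]$.
Thus
\[
P:=\{\by\in\R^m\colon0\le y_1\le\tau\ \text{ and }\ f_i(y_1)\le y_i\le g_i(y_1)\text{ for }i=2,\dotsc,m\}
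\]
is a polytope with constraint matrix $A$.
Each slice of $P$ with fixed $y_1$ is a box.

A vertex of $P$ is a corner of its slice.
Its first coordinate is an integer, because otherwise all $f_i$ and $g_i$ are affine near that coordinate.
Its other coordinates are then integers too, so $P=P_I$.

Consider an edge on which $y_1$ is not constant.
Each of its points is a corner of its slice.
By continuity, for every $i\ge2$ either $y_i=f_i(y_1)$ along the whole edge or $y_i=g_i(y_1)$ along the whole edge.
As $y_i$ is an affine function of $y_1$ on the edge, the coordinate $y_1$ passes through no element of $D_2\cup\dotsb\cup D_m$.
Thus every edge changes $y_1$ by at most one.
A path from a vertex with $y_1=0$ to a vertex with $y_1=\tau$ has at least $\tau$ edges.
\qed

\section{Shadow paths with a Gaussian objective.}\label{secShadow}

To see where the argument comes from, suppose that a normal cone is generated by a basis $B$ of columns of $A$.
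Translation by a column $\ba\in B$ maps the cone into itself and pushes it away from the facet opposite to $\ba$.
If a probability density changes slowly in the direction $\ba$, then little mass is lost in this translation, so little mass can lie near that facet.
We therefore look for a density that changes slowly in the direction of \emph{every} column and is nevertheless generated by few columns.

We construct such a density in Subsection~\ref{secSpanner}.
In Subsection~\ref{secWalls} we bound the mass that it places on the walls.
In Subsection~\ref{secLength} we turn this into a bound on the length of a path.

The following setting covers both forms of our problem.
Let $\cA\subseteq\Z^d$ be a finite set of nonzero vectors that spans $\R^d$ and satisfies $|\det B|\le\Delta$ for every basis $B\subseteq\cA$.
Given numbers $c_{\ba}$, define the {\bf slacks} $s_{\ba}(\by):=c_{\ba}-\ba\T\by$ and the polyhedra
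\[
\Pi:=\{\by\in\R^d\colon s_{\ba}(\by)\ge0\text{ for all }\ba\in\cA\}
\quad\text{and}\quad
\Pi_I:=\conv(\Pi\cap\Z^d).
\]
When dealing with $\Pi_I$, we round each $c_{\ba}$ down to an integer, which does not change $\Pi_I$.
Let $Q$ be either $\Pi$ or $\Pi_I$, and assume $Q\ne\emptyset$.
The recession cone of $Q$ is $\{\by\colon\ba\T\by\le0\text{ for all }\ba\in\cA\}$.
Hence $Q$ is pointed, and the union of its normal cones is $\cone\cA$.

\subsection{Spanners and cofactor vectors.}\label{secSpanner}

A {\bf spanner} is a $d\times k$ matrix $S$ of rank $d$ whose columns belong to $\cA$, with repetitions allowed, such that
\begin{equation}\label{eqSpanner}
\ba\T(SS\T)^{-1}\ba\le4\qquad\text{for all }\ba\in\cA.
\end{equation}
The matrix whose columns are all the vectors in $\cA$ is a spanner, since in this case $SS\T-\ba\ba\T$ is positive semidefinite.
There are also spanners with few columns.
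Up to the constant, these are the volumetric spanners of Hazan and Karnin~\cite{HK}, and the exchange argument below is known; see~\cite{BMV}.

\begin{lemma}\label{lemSpanner}
There is a spanner with $2d-1$ columns.
It can be found with $O(d+\log\Delta)$ column exchanges.
\end{lemma}
\begin{proof}
Start with any $2d-1$ columns from $\cA$ that contain a basis.
By the Cauchy--Binet formula, $1\le\det(SS\T)\le4^d\Delta^2$.
Suppose that $\ba$ violates~\eqref{eqSpanner}, and set $S':=[S|\ba]$.
Then
\[
\det(S'{S'}\T)=\left(1+\ba\T(SS\T)^{-1}\ba\right)\det(SS\T)>4\det(SS\T).
\]
The numbers $\bv\T(S'{S'}\T)^{-1}\bv$, taken over the $2d$ columns $\bv$ of $S'$, sum to $d$.
One of them is at most $1/2$, and deleting that column multiplies the determinant by at least $1/2$.
Each such exchange thus at least doubles $\det(SS\T)$.
\end{proof}

Fix a spanner $S$ with $k$ columns, and define the norm $\|\by\|_S:=\|S\T\by\|_1$.
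By~\eqref{eqSpanner} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eqDominate}
|\ba\T\by|\le2\|S\T\by\|_2\le2\|\by\|_S\qquad\text{for all }\ba\in\cA\text{ and }\by\in\R^d.
\end{equation}

For a basis $B\subseteq\cA$ and $\ba\in B$, the {\bf cofactor vector} $\bg^{B,\ba}\in\Z^d$ is defined by requiring that $\bx\T\bg^{B,\ba}$ be the determinant of $B$ after its column $\ba$ is replaced by $\bx$.
Let $R$ be a number with $\|\bg\|_S\le R$ for every cofactor vector $\bg$.
Then $R\ge1$, and any $R\ge k\Delta$ is a valid choice.
Every $\by\in\R^d$ satisfies $\det B\cdot\by=\sum_{\ba\in B}(\ba\T\by)\,\bg^{B,\ba}$.
Consequently,
\begin{equation}\label{eqCramer}
\|\by\|_S\le\frac{R}{|\det B|}\sum_{\ba\in B}|\ba\T\by|\qquad\text{for every basis }B\subseteq\cA\text{ and all }\by\in\R^d.
\end{equation}

We now define the random objective vector.
Set
\[
\Lambda:=\ln\left(4\max\{k,|\cA|\}\right),\qquad\mu:=\sqrt{2\Lambda},\qquad T:=6\mu R.
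\]
Let $\bxi\in\R^k$ have independent Gaussian entries of mean $\mu$ and variance $1$.
Put $\br:=S\bxi$, and let $p$ be the density of $\br$.
It is a Gaussian density with covariance matrix $SS\T$.
Let $\cE$ be the event $\bxi\in(0,2\mu)^k$.
We have $\Pr(\cE)\ge1-2ke^{-\Lambda}\ge1/2$.
If $\cE$ occurs, then
\begin{equation}\label{eqGood}
\text{$\br$ lies in the interior of $\cone\cA$,}\quad\text{and}\quad|\br\T\by|\le2\mu\|\by\|_S\ \text{ for all }\by\in\R^d.
\end{equation}

\subsection{The total mass of the walls.}\label{secWalls}

An {\bf $(H,\rho)$-labeling} of $Q$ assigns a vector $\Phi(\bv)$ to every vertex $\bv$ so that the following two conditions hold.
First, $\Phi(\bv)$ is a nonnegative combination of vectors in $\cA$ whose coefficients sum to at most $H$.
Second, every bounded edge $[\bv,\bw]$ satisfies
\begin{equation}\label{eqMonotone}
\left(\Phi(\bv)-\Phi(\bw)\right)\T(\bv-\bw)\ge\frac{\|\bv-\bw\|_S}{\rho}.
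\end{equation}
For the rest of this section, assume that $Q$ has an $(H,\rho)$-labeling.

\begin{lemma}\label{lemWalls}
For every $\bx^0\in\R^d$, we have
\[
\sum_{[\bv,\bw]}\frac{\|\bv-\bw\|_S}{\|\bv-\bw\|_2}\int_{W(\bv,\bw)}p(\bx-\bx^0)\,d\bx\ \le\ 2\mu\rho H,
\]
where the sum ranges over the bounded edges of $Q$.
\end{lemma}
\begin{proof}
Write $\tilde p(\bx):=p(\bx-\bx^0)$.
For a vertex $\bv$, apply the divergence theorem on $N(\bv)$ to the vector field $\tilde p\cdot\Phi(\bv)$.
This is permitted because $\tilde p$ and its gradient decay exponentially.
We obtain
\begin{equation}\label{eqDivergence}
\sum_F\Phi(\bv)\T\boldsymbol\nu_F\int_F\tilde p=-\int_{N(\bv)}\Phi(\bv)\T\nabla\tilde p,
\end{equation}
where $F$ ranges over the facets of $N(\bv)$ and $\boldsymbol\nu_F$ is the inner unit normal of $F$.
Add~\eqref{eqDivergence} over all vertices.

Consider the left-hand side.
If $F$ corresponds to an unbounded edge, then $-\boldsymbol\nu_F$ lies in the recession cone of $Q$.
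Its term is nonnegative because $\Phi(\bv)\in\cone\cA$.
A wall $W(\bv,\bw)$ occurs twice, and its two terms add up to
\[
\frac{\left(\Phi(\bv)-\Phi(\bw)\right)\T(\bv-\bw)}{\|\bv-\bw\|_2}\int_{W(\bv,\bw)}\tilde p.
\]
By~\eqref{eqMonotone}, the left-hand side is at least $1/\rho$ times the sum in the lemma.

The normal cones have disjoint interiors, so the right-hand side is at most
\[
H\int_{\R^d}\max_{\ba\in\cA}|\ba\T\nabla p|=H\cdot\E\max_{\ba\in\cA}\left|\ba\T(SS\T)^{-1}(\br-\E\br)\right|.
\]
The variable $\ba\T(SS\T)^{-1}(\br-\E\br)$ is a centered Gaussian of variance $\ba\T(SS\T)^{-1}\ba\le4$.
By~\eqref{eqMax}, the expectation is at most $2\sqrt{2\ln(2|\cA|)}\le2\mu$.
\end{proof}

\subsection{The length and the endpoints of a shadow path.}\label{secLength}

Fix $\bh\in\cone\cA$, and consider the objective vectors $\br+t\bh$ for $0\le t\le T$.
With probability one, this segment avoids the faces of dimension at most $d-2$ of all normal cones, and neither of its endpoints lies in the linear span of a wall.
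If $\cE$ occurs, then the segment lies in the interior of $\cone\cA$ by~\eqref{eqGood}, so it also avoids the facets that correspond to unbounded edges.
It then visits a sequence of normal cones in which consecutive cones share a wall.
The corresponding vertices form a path from the unique maximizer of $\br$ to the unique maximizer of $\br+T\bh$.
We call it the {\bf shadow path of $\bh$}.
Its length is the number of walls that the segment meets.

\begin{lemma}\label{lemLength}
Let $U\ge1$ satisfy $|\bh\T(\bv-\bw)|\le U\|\bv-\bw\|_S$ for every bounded edge $[\bv,\bw]$.
Conditioned on $\cE$, the expected length of the shadow path of $\bh$ is at most
\[
16\Lambda\rho H\left(1+\ln(3UR)\right).
\]
\end{lemma}
\begin{proof}
Consider a bounded edge $[\bv,\bw]$, and put $\by:=\bv-\bw$ and $W:=W(\bv,\bw)$.
Suppose that $\cE$ occurs and $\br+t\bh\in W$.
Then $t|\bh\T\by|=|\br\T\by|$, so~\eqref{eqGood} shows that $t$ belongs to the deterministic set
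\[
I:=\left\{t\in[0,T]\colon t|\bh\T\by|\le2\mu\|\by\|_S\right\}.
\]
If $\bh\T\by=0$, then the segment meets $W$ with probability zero.
Otherwise, the map $(\bx,t)\mapsto\bx-t\bh$ is injective on $W\times I$ and has Jacobian $|\bh\T\by|/\|\by\|_2$.
In both cases,
\begin{align*}
\Pr(\cE\text{ occurs and the segment meets }W)
&\le\int_I\frac{|\bh\T\by|}{\|\by\|_2}\int_Wp(\bx-t\bh)\,d\bx\,dt\\
&\le\int_0^T\min\left\{U,\frac{2\mu}{t}\right\}\frac{\|\by\|_S}{\|\by\|_2}\int_Wp(\bx-t\bh)\,d\bx\,dt.
\end{align*}
Sum over the bounded edges and apply Lemma~\ref{lemWalls} with $\bx^0=t\bh$.
The sum is at most
\[
2\mu\rho H\int_0^T\min\left\{U,\frac{2\mu}{t}\right\}dt=4\mu^2\rho H\left(1+\ln\frac{UT}{2\mu}\right)=8\Lambda\rho H\left(1+\ln(3UR)\right).
\]
Dividing by $\Pr(\cE)\ge1/2$ proves the lemma.
\end{proof}

For a basis $B\subseteq\cA$, define
\[
\bh^B:=\sum_{\ba\in B}\ba\qquad\text{and}\qquad\sigma_B(\by):=\sum_{\ba\in B}s_{\ba}(\by).
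\]

\begin{lemma}\label{lemEnds}
The following statements hold.
\begin{enumerate}
\item[(i)] Suppose that $\cE$ occurs and $\bw$ maximizes $\br+T\bh^B$ over $Q$.
Then $\sigma_B(\bw)\le2\sigma_B(\bz)$ for every $\bz\in Q$.
\item[(ii)] Let $\bz^1,\bz^2\in Q$, and let $B^1,B^2\subseteq\cA$ be bases.
There are vertices $\bw^1,\bw^2$ of $Q$ such that $\sigma_{B^i}(\bw^i)\le2\sigma_{B^i}(\bz^i)$ for $i=1,2$, and
\[
\dist(\bw^1,\bw^2)\le32\Lambda\rho H\left(1+\ln(6dR)\right).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Slacks are nonnegative on $Q$, so $|\ba\T(\bw-\bz)|\le s_{\ba}(\bw)+s_{\ba}(\bz)$.
The optimality of $\bw$, together with~\eqref{eqGood} and~\eqref{eqCramer}, gives
\[
T\left(\sigma_B(\bw)-\sigma_B(\bz)\right)=T(\bh^B)\T(\bz-\bw)\le\br\T(\bw-\bz)\le2\mu R\left(\sigma_B(\bw)+\sigma_B(\bz)\right).
\]
Substituting $T=6\mu R$ yields the claim.

(ii) By~\eqref{eqDominate}, Lemma~\ref{lemLength} applies to $\bh^{B^1}$ and to $\bh^{B^2}$ with $U=2d$.
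For some outcome in $\cE$, the total length of the two shadow paths is therefore at most the stated bound.
Both paths start at the maximizer of $\br$.
Let $\bw^1$ and $\bw^2$ be their other endpoints, and apply (i).
\end{proof}

\section{A proof of Theorem~\ref{thmP}.}\label{secP}

We first bound $\diam\Pi$ in the setting of Section~\ref{secShadow}.
For each vertex $\bv$ of $\Pi$, choose a basis $B(\bv)\subseteq\cA$ of constraints that are tight at $\bv$, and set $\Phi(\bv):=\bh^{B(\bv)}$.
If $\bw\in\Pi$ and $\ba\in B(\bv)$, then $\ba\T(\bv-\bw)=s_{\ba}(\bw)\ge0$.
Hence~\eqref{eqCramer} gives
\[
\Phi(\bv)\T(\bv-\bw)=\sum_{\ba\in B(\bv)}|\ba\T(\bv-\bw)|\ge\frac{\|\bv-\bw\|_S}{R}.
\]
For an edge $[\bv,\bw]$, add the same inequality with $\bv$ and $\bw$ interchanged.
This shows that $\Phi$ is a $(d,R)$-labeling.

The vertex $\bv$ is the only point of $\Pi$ at which $\sigma_{B(\bv)}$ vanishes.
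Thus, if we apply Lemma~\ref{lemEnds}~(ii) to two vertices $\bz^1,\bz^2$ and the bases $B(\bz^1),B(\bz^2)$, then $\bw^i=\bz^i$.
Therefore,
\begin{equation}\label{eqGeneralP}
\diam\Pi\le32\Lambda Rd\left(1+\ln(6dR)\right).
\end{equation}

Now let $d=m$, and let $\cA$ be the set of nonzero columns of $A$.
Among inequalities with the same column, keep only a tightest one, so that $\Pi=P$.
Take the spanner from Lemma~\ref{lemSpanner}.
Using the column bound~\eqref{eqColumns}, we have
\begin{equation}\label{eqParameters}
d=m,\qquad R=2m\Delta,\qquad\Lambda\in O(\log(m\Delta)).
\end{equation}
Substituting these values into~\eqref{eqGeneralP} proves the theorem.
\qed

\medskip
We remark that integrality plays a minor role in this proof.
Let $A$ be a real matrix such that all entries of $B^{-1}A$ are at most $\kappa$ in absolute value for every basis $B$ of its columns.
A choice of $2m-1$ columns that maximizes $\det(SS\T)$ is a spanner by the proof of Lemma~\ref{lemSpanner}.
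It satisfies $\|\by\|_S\le2m\kappa\sum_{\ba\in B}|\ba\T\by|$, which is the only form in which~\eqref{eqCramer} was used.
Hence $\diam P\in O(\kappa m^2\log n\log(m\kappa))$.

\section{A proof of Theorem~\ref{thmPI}.}\label{secPI}

We again work in the setting of Section~\ref{secShadow}, now with $Q=\Pi_I$.
All slacks at integer points are integers.

A vertex of $\Pi_I$ need not satisfy any constraint of $\Pi$ with equality.
Gribanov et al.~\cite{GMS} showed that it does have a basis of constraints whose slacks are less than $\Delta$.
We need a variant in which the slacks are bounded in terms of the determinant of the basis itself, so that this determinant cancels in~\eqref{eqCramer}.
The bases at different vertices must also be chosen consistently, so that~\eqref{eqMonotone} holds.
We meet both requirements by minimizing a concave function of the slacks that carries a reward for large determinants.

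Set $K:=\lceil5+2\ln\Delta\rceil$.
For integers $j,s\ge0$, define
\[
\gamma_j:=1+\sum_{i=j+1}^{K\Delta}\frac1i,\qquad q(s):=\sum_{j=0}^{s-1}\gamma_j,\qquad\omega(s):=\gamma_s+\frac{1}{2(s+1)},
\]
where empty sums are zero.
Since $\ln K\le K/2$, we have $\gamma_0+1/2\le5/2+\ln K+\ln\Delta\le K$.
The sequence $\gamma_j$ is nonincreasing and at least $1$, so
\begin{equation}\label{eqq}
s\le q(s)\le Ks\qquad\text{and}\qquad0\le\omega(s)\le K.
\end{equation}
Furthermore, all integers $0\le s<K\Delta$ and $s'\ge0$ satisfy
\begin{equation}\label{eqConcave}
q(s')\le q(s)+\omega(s)(s'-s)-\frac{|s'-s|}{2(s+1)}.
\end{equation}
For $s'\ge s$, this is the inequality $q(s')-q(s)\le\gamma_s(s'-s)$.
For $s'<s$, it follows from $q(s)-q(s')\ge\gamma_{s-1}(s-s')$ and $\gamma_{s-1}=\gamma_s+1/s\ge\omega(s)+1/(2(s+1))$.

For each vertex $\bz$ of $\Pi_I$, define
\[
f(\bz):=\min\left\{\sum_{\ba\in B}q\left(s_{\ba}(\bz)\right)-K|\det B|\ \colon\ B\subseteq\cA\text{ is a basis}\right\},
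\]
and let $B(\bz)$ be a basis that attains the minimum.

\begin{lemma}\label{lemDeep}
For every vertex $\bz$ of $\Pi_I$ and every $\ba\in B(\bz)$, we have $s_{\ba}(\bz)+1\le K|\det B(\bz)|$.
\end{lemma}
\begin{proof}
Write $B:=B(\bz)$, and suppose that $s_{\ba}(\bz)\ge K|\det B|$ for some $\ba\in B$.
Let $\bg:=\bg^{B,\ba}$, which is a nonzero integer vector.
Consider any $\ba'\in\cA$ with $\bg\T\ba'\ne0$.
Replacing $\ba$ by $\ba'$ in $B$ gives a basis of absolute determinant $|\bg\T\ba'|$.
By~\eqref{eqq} and the choice of $B$,
\[
Ks_{\ba'}(\bz)-K|\bg\T\ba'|\ \ge\ q(s_{\ba'}(\bz))-K|\bg\T\ba'|\ \ge\ q(s_{\ba}(\bz))-K|\det B|\ \ge\ 0.
\]
Thus $|\bg\T\ba'|\le s_{\ba'}(\bz)$ for all $\ba'\in\cA$.
Both $\bz+\bg$ and $\bz-\bg$ then lie in $\Pi\cap\Z^d$, which is impossible because $\bz$ is a vertex of $\Pi_I$.
\end{proof}

\begin{lemma}\label{lemLabel}
The vectors $\Phi(\bz):=\sum_{\ba\in B(\bz)}\omega(s_{\ba}(\bz))\,\ba$ form a $(Kd,KR)$-labeling of $\Pi_I$.
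\end{lemma}
\begin{proof}
By~\eqref{eqq}, the coefficients are nonnegative and sum to at most $Kd$.
Let $\bz$ and $\bw$ be vertices, and write $B:=B(\bz)$.
We have $s_{\ba}(\bw)-s_{\ba}(\bz)=\ba\T(\bz-\bw)$.
Lemma~\ref{lemDeep} shows that $s_{\ba}(\bz)<K\Delta$ for $\ba\in B$, so~\eqref{eqConcave} applies.
Therefore,
\begin{align*}
f(\bw)&\le\sum_{\ba\in B}q\left(s_{\ba}(\bw)\right)-K|\det B|\\
&\le f(\bz)+\Phi(\bz)\T(\bz-\bw)-\frac{1}{2K|\det B|}\sum_{\ba\in B}|\ba\T(\bz-\bw)|\\
&\le f(\bz)+\Phi(\bz)\T(\bz-\bw)-\frac{\|\bz-\bw\|_S}{2KR}.
\end{align*}
The second inequality uses~\eqref{eqConcave} and Lemma~\ref{lemDeep}, and the third uses~\eqref{eqCramer}.
Add the same inequality with $\bz$ and $\bw$ interchanged.
The values of $f$ cancel, and we obtain~\eqref{eqMonotone} with $\rho=KR$.
\end{proof}

In $\Pi_I$, the shadow paths of Lemma~\ref{lemEnds} end only near the prescribed vertices.
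The next lemma bridges the remaining distance by a variant of the argument of Kleinschmidt and Onn~\cite{KO}.

\begin{lemma}\label{lemLocal}
Let $B\subseteq\cA$ be a basis, and let $\bz,\bw$ be vertices of $\Pi_I$ with $\sigma_B(\bw)\le2\sigma_B(\bz)$.
Then
\[
\dist(\bz,\bw)\le(5+2\ln d)\,\sigma_B(\bz).
\]
\end{lemma}
\begin{proof}
Let $\varphi$ be an affine function that is nonnegative on a face $G$ of $\Pi_I$ and integer valued on $\Z^d$.
If a vertex $\bv$ of $G$ does not minimize $\varphi$ over $G$, then $\varphi$ decreases along some edge of $G$ at $\bv$.
This edge is bounded, and $\varphi$ decreases by at least one.
Hence
\begin{equation}\label{eqDescent}
\text{$\bv$ is within $\varphi(\bv)$ edges of the face of $G$ on which $\varphi$ is minimal.}
\end{equation}

Put $\sigma:=\sigma_B(\bz)$, and let $F$ be the face of $\Pi_I$ on which $\sigma_B$ is minimal.
By~\eqref{eqDescent}, we can move $\bz$ and $\bw$ to $F$ along at most $3\sigma$ edges in total.
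On $F$ we have $\sigma_B\le\sigma$.

Suppose that the two current vertices $\bv$ and $\bv'$ lie in a face $G\subseteq F$ of dimension $j\ge1$.
As $B$ is a basis, at least $j$ of the slacks $s_{\ba}$ with $\ba\in B$ are not constant on $G$.
One of these satisfies $s_{\ba}(\bv)+s_{\ba}(\bv')\le2\sigma/j$.
By~\eqref{eqDescent}, at most $2\sigma/j$ edges bring both vertices into a common proper face of $G$.
We repeat this step until the face is a point.
The repetitions use at most $\sum_{j=1}^d2\sigma/j\le2\sigma(1+\ln d)$ edges.
\end{proof}

Let $\bz^1$ and $\bz^2$ be vertices of $\Pi_I$, and set $B^i:=B(\bz^i)$.
Lemma~\ref{lemDeep} gives $\sigma_{B^i}(\bz^i)\le K\Delta d$.
Apply Lemma~\ref{lemEnds}~(ii) with the labeling of Lemma~\ref{lemLabel}, and connect $\bw^i$ to $\bz^i$ by Lemma~\ref{lemLocal}.
This proves
\begin{equation}\label{eqGeneralPI}
\diam\Pi_I\le32K^2\Lambda Rd\left(1+\ln(6dR)\right)+2K\Delta d\,(5+2\ln d).
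\end{equation}
The theorem follows from~\eqref{eqParameters} and $K\in O(\log\Delta)$.
\qed

\medskip
Apart from logarithms, a factor of $m$ separates Theorems~\ref{thmP} and~\ref{thmPI} from Proposition~\ref{propLower}.
We do not know whether $\Delta m$ is the correct order of magnitude.

\section{A proof of Theorem~\ref{thmBox}.}\label{secBox}

Set $d:=n-m$.
We may assume $d\ge1$, since otherwise $\LP$ is a point.
By the Hermite normal form~\cite[Chapter 4]{S}, there is a matrix $V\in\Z^{n\times n}$ with $|\det V|=1$ and $AV=[C|\mathbf 0]$, where $C\in\Z^{m\times m}$ is invertible.
Let $Y$ consist of the last $d$ columns of $V$.
These columns form a basis of the lattice $\ker A\cap\Z^n$.
The first $m$ rows of $V^{-1}$ form the matrix $C^{-1}A$.
By Jacobi's formula for complementary minors, each $d\times d$ minor of $Y$ equals an $m\times m$ minor of $C^{-1}A$ up to sign.
Its absolute value is thus at most $\Delta$.

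Choose $\bx^0\in\LP$, and choose it in $\IP$ if $\IP\neq\emptyset$.
The map $\by\mapsto\bx^0+Y\by$ is an affine bijection from
\[
\Pi:=\{\by\in\R^d\colon\bl-\bx^0\le Y\by\le\bu-\bx^0\}
\]
onto $\LP$.
If $\IP\ne\emptyset$, then it also maps $\Pi_I$ onto $\conv\IP$.
Let $\cA$ consist of the nonzero rows of $Y$ that have a finite upper bound and the negatives of the nonzero rows that have a finite lower bound.
As before, we keep one tightest inequality for each vector.
The set $\cA$ spans $\R^d$ because $\LP$ has a vertex.

Use all of $\cA$ as the spanner $S$.
Then $k\le2n$ and $\Lambda\le\ln(8n)$.
A cofactor vector $\bg$ is orthogonal to $d-1$ different rows of $Y$, so $Y\bg$ has at most $n-(d-1)=m+1$ nonzero entries.
Each of them is a $d\times d$ minor of $Y$ up to sign.
We may therefore take $R=2(m+1)\Delta$.
Substituting these values into~\eqref{eqGeneralP} and~\eqref{eqGeneralPI} proves both bounds.
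\qed

\section{A proof of Theorem~\ref{thmSimplex}.}\label{secSimplex}

We use the spanner, the labeling, and the parameters~\eqref{eqParameters} from Section~\ref{secP}.
Let $\bv$ be the initial vertex.
The rule samples $\bxi$ until $\cE$ occurs.
It then moves the objective vector from $\br+T\bh^{B(\bv)}$ to $\br$, and from $\br$ to $\br+T\bb$.
Note that $\bb\in\cone\cA$ because the maximum is finite.

By Lemma~\ref{lemEnds}~(i), the first objective vector is maximized at $\bv$.
The first segment therefore traces the shadow path of $\bh^{B(\bv)}$ backwards, and Lemma~\ref{lemLength} applies to it with $U=2m$.

Every edge of $P$ is orthogonal to $m-1$ linearly independent columns of $A$, so it is parallel to a cofactor vector $\bg$.
The number $\bb\T\bg$ is an $m\times m$ minor of $[A|\bb]$ up to sign, and $\|\bg\|_S\ge1$.
Thus Lemma~\ref{lemLength} applies to the second segment with $U=\Delta_{\bb}$.
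The expected number of edges on the two paths together is at most
\[
16\Lambda Rm\left(2+\ln(6mR)+\ln(3\Delta_{\bb}R)\right)\in O\left(\Delta m^2\log(m\Delta)\log(m\Delta_{\bb})\right).
\]

It remains to show that the last vertex $\bw$ is optimal for $\bb$.
If it is not, then some edge leaves $\bw$ in a direction $\bg$ with $\bb\T\bg>0$, where $\bg$ is a cofactor vector up to sign.
Integrality gives $\bb\T\bg\ge1$.
By~\eqref{eqGood},
\[
(\br+T\bb)\T\bg\ge-2\mu R+6\mu R>0,
\]
which contradicts the fact that $\bw$ maximizes $\br+T\bb$.
\qed

\end{document}
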